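\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tO}{\tilde O}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\Large Perfect Matchings in Regular Bipartite Graphs and Flow Rounding\\
in $\tO(\log^{5/3} n)$ Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the space and the parallel time needed to find a perfect matching in a
regular bipartite graph and, more generally, to round a fractional flow to an
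integral one. The classical algorithms (due to Lev, Pippenger and Valiant, and
to Cohen) compute one Euler partition for each bit of the fractional solution.
This approach takes $O(\log^2 n)$ space or parallel time. To our knowledge no
$o(\log^2 n)$ bound was known for arbitrary degrees, even when the degree is a
power of two.

We give a deterministic algorithm for both problems that uses
$\tO(\log^{5/3} n)$ space, where $\tO$ hides powers of $\log\log n$. With
randomization it runs in $\tO(\log^{5/3} n)$ time on an EREW PRAM with
polynomially many processors. The algorithm uses short random walks to move the
fractional solution onto arcs that carry a large amount of flow. Sampling cycles
then leaves a solution with only $O(\log^{2/3} n)$ fractional bits. The same
bounds follow for finding a permutation in the support of a doubly stochastic
matrix, for matrix rounding, and for finding a $2$-factor in a regular graph of
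even degree.
\end{abstract}

\section{Introduction}

A bipartite multigraph is $d$-regular if each vertex meets exactly $d\ge1$
edges. K\H{o}nig~\cite{konig} proved that such a graph has a perfect matching.
One way to see this is to send $1/d$ units of flow across every edge from left
to right. The net flow out of each vertex is then an integer, and any flow with
this property can be \emph{rounded}: the value on each arc can be replaced by
its floor or its ceiling without changing the net flow out of any vertex.

The sequential complexity of the matching problem is well understood. Cole, Ost
and Schirra~\cite{cos} gave a linear time algorithm, and Goel, Kapralov and
Khanna~\cite{gkk} gave a randomized algorithm whose running time is nearly
linear in the number of vertices. Much less is known about space and parallel
time. The basic tool here is the Euler partition~\cite{gabow}: if $d$ is even,
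split the edges into closed trails and keep every other edge, which halves the
degree. On inputs of length $n$ this takes $O(\log n)$ space or parallel time.
In 1981, Lev, Pippenger and Valiant~\cite{lpv} used it to place the problem in
NC, with running time $O(\log n\log d)$ when $d$ is a power of two.
Cohen~\cite{cohen} rounded arbitrary flows in the same way, clearing one bit of
the flow with each of $O(\log n)$ successive Euler partitions. This gives
$O(\log^2 n)$ space and parallel time for every $d$, and her procedure is still
the rounding step of recent parallel and distributed flow algorithms (e.g.,
\cite{fdv}). Sharan and Wigderson~\cite{sw} gave a different $O(\log^2 n)$ time
algorithm for cubic bipartite graphs.

Recently, Chatterjee, Ghosh, Gurjar, Raj and Thierauf~\cite{cggrt} showed that
matching in general bipartite graphs is in NC. That problem is
NL-hard~\cite{csv}, so solving it in $o(\log^2 n)$ space would improve Savitch's
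theorem. No such obstacle is known for regular graphs, and it is natural to ask
whether the $\log^2 n$ bound can be beaten there. We show that it can.

Throughout, $n$ bounds the length of the input, and $\tO(\cdot)$ hides factors
polynomial in $\log\log n$. Space is measured in bits of work space, with a
read-only input and a write-only output. Rational numbers are given as pairs of
binary integers. For a directed multigraph $G=(V,E)$, a \emph{flow} is any vector
$f\in\mathbb{R}^E$, possibly with negative entries. Its \emph{divergence}
$\partial f(v)$ is the flow out of $v$ minus the flow into $v$.

\subsection{Our Results and Techniques}

We prove the following bound for regular graphs of every degree.

\begin{theorem}\label{thm:matching}
A perfect matching in a regular bipartite multigraph can be found
deterministically in space $\tO(\log^{5/3} n)$. It can also be found, with high
probability, in time $\tO(\log^{5/3} n)$ on a randomized EREW PRAM with
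$n^{O(1)}$ processors.
\end{theorem}

This is a special case of a result on flows.

\begin{theorem}\label{thm:flow}
Given a rational flow $x$ such that $\partial x$ is integral, one can find,
within the bounds of Theorem~\ref{thm:matching}, an integral flow $y$ with
$\partial y=\partial x$ and $\lfloor x_e\rfloor\le y_e\le\lceil x_e\rceil$ for
every arc $e$.
\end{theorem}

It is easy to find an integral flow with the right divergence if negative values
are allowed. The difficulty is to keep the flow nonnegative, since an arc with a
tiny value cannot absorb any error. We therefore look for a nonnegative solution
that is large on a set of \emph{heavy} arcs, together with a signed solution of
moderate size that uses heavy arcs only. Their difference splits into cycles
that decrease only heavy arcs. Sampling these cycles gives a nonnegative
solution with $O(\log^{2/3}n)$ fractional bits, and Euler partitions remove
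those bits.

The heavy arcs are built in $O(s)$ phases, where $s\approx\log^{1/3}n$. A phase
consists of $O(s)$ rounds, each of which shrinks the unfinished part of the flow
by a factor of about $2^s$ at the price of congestion $2^{O(s)}$. The congestion
only adds up within a phase, and it multiplies only from one phase to the next.
The total shrinkage is thus $2^{\Omega(s^3)}$, which suffices to finish, while
the total congestion is just $2^{O(s^2)}$.

We use several known techniques. Subtracting a partial matching from a regular
bipartite graph leaves a flow that is balanced at all matched vertices. This is
the matching graph of~\cite{gkk}, and we apply it to a whole distribution of
matchings. Those matchings come from local degree halving~\cite{hkp,fischer}
after an initial sampling step, much as in Cohen and Roghani~\cite{cr}. Our
clustering step combines the entropy bound for random walks
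(see~\cite{bdky}) with the random partitions of~\cite{ckr}. Cycle sampling is a
form of randomized rounding~\cite{rt}, which we derandomize by gradually
increasing independence, as in~\cite{crsw}.

Theorem~\ref{thm:flow} also applies to other classical existence theorems.

\begin{corollary}\label{cor:apps}
Within the bounds of Theorem~\ref{thm:matching} one can find
\begin{itemize}
\item[(a)] a permutation in the support of a rational doubly stochastic matrix;
\item[(b)] a rounding of the entries of a rational matrix in which every row sum
and column sum is also rounded to its floor or its ceiling;
\item[(c)] a $2$-factor of a regular graph of positive even degree.
\end{itemize}
\end{corollary}

\subsection{Organization}

Section~\ref{sec:main} contains the algorithm and its analysis for nonnegative
flows with a fixed polynomial denominator. In Section~\ref{sec:general} we
reduce arbitrary flows to this case and deduce Theorems~\ref{thm:matching}
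and~\ref{thm:flow} and Corollary~\ref{cor:apps}.

\section{Rounding Flows with Polynomial Denominators}\label{sec:main}

We take $n$ to be a sufficiently large power of two with $|V|,|E|\le n$, and set
\[
s=\lceil\log^{1/3}n\rceil,\qquad \alpha=2^s,\qquad \beta=16\alpha^3,\qquad
\lambda=\alpha^s,\qquad q=n^{10},\qquad W=q/\lambda .
\]
Logarithms are to base two, and $\ell$ is the least power of two with
$\ell\ge\log^{20}n$. Any fixed power of $\log n$ is at most $\alpha$, and any
fixed power of $\lambda$ is at most $n$.

The algorithm is a sequence of \emph{steps}, whose inputs and outputs have
length at most $n^c$ for an absolute constant $c$. A step is either a logspace
computation or an estimation of random walk probabilities. Logspace suffices for
sorting, for arithmetic~\cite{hab}, for traversing trees and chains of pointers,
and for finding connected components and spanning forests~\cite{reingold}. For
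steps of the second kind we use the following result of Ahmadinejad et
al.~\cite[Theorem 1.1]{akmpsv}.

\begin{theorem}[\cite{akmpsv}]\label{thm:walk}
Given an undirected or Eulerian directed multigraph of size $n^{O(1)}$ and
$j\le n^{O(1)}$, the $j$-step random walk probabilities can be computed to within
any fixed inverse polynomial additive error, deterministically, in space
$\tO(\log n)$.
\end{theorem}

The goal of this section is the following.

\begin{proposition}\label{prop:main}
Let $x\in\Z^E$ satisfy $1\le x_e\le 2q$ for all $e$ and
$\partial x\equiv0\pmod q$. A nonnegative integral flow with divergence
$\partial x/q$ can be found in $O(s^2\log\log n)$ steps, and within the bounds
of Theorem~\ref{thm:matching}.
\end{proposition}

We first develop subroutines for sampling, clustering and approximate matching.
We then define the state kept by the algorithm and prove the main lemma, which
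creates heavy arcs. The algorithm and its analysis come last.

\subsection{Decomposing and Sampling Flows}

Paths and cycles are simple, and may traverse arcs in either direction. For a
path or cycle $P$, the flow $[P]$ is $+1$ on its forward arcs and $-1$ on its
backward arcs. For a multiset $\cP$ we put $[\cP]=\sum_{P\in\cP}[P]$. Absolute
values of flows and inequalities between flows are taken entrywise.

\begin{lemma}\label{lm:basic}
Each of the following can be done in logspace.
\begin{itemize}
\item[(a)] Given a flow $f$ on $G$ with $\partial f\in\gamma\Z^V$, find
$f'\in\gamma\Z^E$, supported within the support of $f$, with
$\partial f'=\partial f$ and $|f'-f|\le n\gamma$.
\item[(b)] Given a walk, erase its loops to obtain a path with the same ends.
\item[(c)] Write an integral flow $f$ with polynomially bounded entries as a sum
of cycles and $\|\partial f\|_1/2$ paths. The paths run from vertices of positive
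divergence to vertices of negative divergence, and each arc $e$ is traversed
only in the direction given by the sign of $f_e$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take a spanning forest of the support and round down the arcs outside it.
The values on the forest are then determined by the divergence. They are
multiples of $\gamma$, and each changes by at most the total change outside the
forest.

(b) Start at the first vertex. Repeatedly jump to the last visit of the current
vertex and take the next arc of the walk. This is the usual chronological loop
erasure.

(c) Replace $e$ by $|f_e|$ unit arcs, oriented by the sign of $f_e$, and pair as
many incoming with outgoing arcs as possible at each vertex. This yields closed
walks and $\|\partial f\|_1/2$ open walks. Apply (b) to every prefix of each
walk. Extending a prefix by one arc either extends its loop erasure or removes
one cycle. Output these cycles and the final path.
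\end{proof}

Suppose we have polynomially many lists, and each entry of a list \emph{uses} a
subset of polynomially many \emph{resources}. The \emph{load} of a resource is
the sum, over the lists, of the fraction of entries that use it.

\begin{lemma}\label{lm:select}
Let all lists have the same length $T$, a power of two with
$\ell\le T\le n^{O(1)}$. In $O(\log\log n)$ steps one can replace each list by
$\ell$ of its entries, with repetitions allowed, so that each load $L$ changes by
at most $(L+1)^{3/4}$. In particular, one can choose one entry from each list so
that a resource of load $L$ is used at most $2\ell(L+1)$ times.
\end{lemma}

\begin{proof}
We show how to pass in one step from length $T$ to length
$T'=\max\{\ell,2^{\lceil(\log T)/2\rceil}\}$. Give each list $T'$ slots, and fill
each slot with a random entry of the list. Fix a resource of load $L$, let
$K=(L+1)T'$, and let $X$ be the number of slots that use the resource. Let $k$
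be the least even integer with $k\ge c\log n/\log K$, where $c$ is a large
constant. Then $k=O(K^{0.05})$ and $n^c\le K^k\le n^{O(1)}$. With independent
random bits, $X$ has mean $LT'\le K$, and Bernstein's inequality gives
\[
\E(X-LT')^k\le\bigl(O(kK+k^2)\bigr)^{k/2}\le K^{0.55k}.
\]
As a function of the random bits, $X$ is a sum of $LTT'\le K^3$ indicators of
subcubes. Each has Fourier $\ell_1$-norm one, so $(X-LT')^k$ has Fourier
$\ell_1$-norm at most $(2K^3)^k=n^{O(1)}$. Its expectation therefore changes by
at most one if the bits come from a small-bias space with a suitable inverse
polynomial bias. Such a space has polynomial size and is constructible in
logspace~\cite{nn,aghp}. By Markov's inequality, $|X-LT'|>K^{3/4}$ with
probability at most $2K^{-k/5}\le2n^{-c/5}$. So some seed works for all
resources, and we find it by enumeration.

The new load $X/T'$ differs from $L$ by at most $(L+1)^{3/4}\ell^{-1/4}$. The
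length reaches $\ell$ after $O(\log\log n)$ steps, during which $L+1$ at most
doubles. Summing the changes proves the first claim. For the second, take the
first entry of each new list.
\end{proof}

\begin{lemma}\label{lm:cycles}
Let $\delta\le\gamma\le1$ be powers of two with $\delta\ge n^{-O(1)}$, and let
$\eta=\ell\gamma$. Let $z\in\delta\Z^E$ be a circulation with polynomially
bounded entries. In $O(\log\log n)$ steps one can find a circulation
$\textsc{Sample}(z)=z'\in\gamma\Z^E$ such that each $z'_e$ is zero or has the
sign of $z_e$, and
\[
|z'_e-z_e|\le\eta\,\bigl(|z_e|/\eta+1\bigr)^{3/4}.
\]
\end{lemma}

\begin{proof}
Decompose $z/\delta$ into cycles by Lemma~\ref{lm:basic}(c), and arrange them in
lists of length $\eta/\delta$, padding with empty cycles. With the arcs as
resources, $e$ has load $|z_e|/\eta$. Apply Lemma~\ref{lm:select} and send
$\gamma$ units around each selected cycle.
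\end{proof}

\subsection{Clustering by Random Walks}

The next lemma finds clusters within which flow can be spread very thinly.

\begin{lemma}\label{lm:cluster}
Let $B$ be an undirected multigraph with $\nu\le n^2$ vertices and maximum degree
at most $W$, and let $T=Wn^4/4$. In $O(1)$ steps one can partition the vertices
into clusters, and compute for each pair $(a,b)$ in the same cluster a list of
$T$ paths of $B$ from $a$ to $b$, such that:
\begin{itemize}
\item[(i)] at most $\nu W/\alpha$ edges join different clusters, and each listed
path has at most $\beta$ edges;
\item[(ii)] for any multiset of such pairs in which each vertex occurs at most
$\Delta$ times, if a uniformly random path is drawn from the list of each pair,
then each edge lies on at most $\Delta\beta/W$ paths in expectation.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the walk that crosses each incident non-loop edge with probability
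$1/(2W)$ and otherwise stays in place. Its transition matrix $R$ is symmetric,
and $R_{aa}\ge1/2$. Let $p^j_a$ be its distribution after $j$ moves from $a$, and
let $t=\alpha^3$.

\emph{Neighbors have close distributions.} Let $H_j\in[0,\nu\ln\nu]$ be the sum
over $a$ of the entropy of $p_a^j$. Since $p_a^{j+1}=\sum_bR_{ab}p_b^j$ and $R$ is
doubly stochastic,
\[
H_{j+1}-H_j=\sum_{a,b}R_{ab}\,\mathrm{KL}\bigl(p_b^j\,\|\,p_a^{j+1}\bigr).
\]
For some $j<t$ this is at most $(\nu\ln\nu)/t$. Put
$D_{ab}=\|p_b^j-p_a^{j+1}\|_1$. The inequalities of Pinsker and Cauchy--Schwarz
give $\sum R_{ab}D_{ab}\le\nu\sqrt{2(\ln\nu)/t}$. Since
$\|p_a^j-p_b^j\|_1\le D_{aa}+D_{ab}$ and $R_{aa}\ge1/2$,
\[
\sum_{ab\in E(B)}\|p_a^j-p_b^j\|_1
=W\sum_{a,b}R_{ab}\|p_a^j-p_b^j\|_1\le3\nu W\sqrt{2(\ln\nu)/t}.
\]
Use Theorem~\ref{thm:walk} to compute estimates $\tilde p^i_a$ for all $i<t$, with
entries in $n^{-4}\Z$ and entrywise error at most $n^{-3}$. Define
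$\dist(a,b)=\|\tilde p_a^j-\tilde p_b^j\|_1$, choosing the $j$ that minimizes the
sum of $\dist$ over the edges. This sum is $O(\nu W\sqrt{(\log n)/t})$.

\emph{The clusters.} Choose a radius $r$ uniformly from
$\{(t+i)/(8t):0\le i<t\}$. Independently, give the vertices $3$-wise independent
uniform ranks in $\{0,\dots,n^2-1\}$, with ties broken by name. The center of $a$
is the vertex of least rank within distance $r$ of $a$. Vertices with the same
center form a cluster, so clusters have diameter at most $1/2$.

Fix an edge $ab$ and order the vertices by their distance from $\{a,b\}$. If the
edge is cut, then for some $i$ the $i$-th vertex is within distance $r$ of
exactly one of $a,b$, and has the least rank among the first $i$ vertices. The
first event has probability at most $8\dist(a,b)+1/t$. For $i\ge2$, given that
the $i$-th vertex has rank $\rho>0$, the second event has probability at most
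$n^2/((i-1)\rho)$ by Chebyshev's inequality. Averaging over $\rho$ bounds it by
$O((\log n)/i)$. Summing over $i$ and over the edges, the expected number of cut
edges is $O(\nu W\log^{2.5}n/\sqrt t)\le\nu W/\alpha$. We try all choices and
keep the best.

\emph{The paths.} Let $F_a$ be the flow that sends
$\sum_{i<j}(p_a^i(v)-p_a^i(v'))/(2W)$ from $v$ to $v'$ along each edge $vv'$. Then
\[
\partial F_a=\mathbf 1_a-p_a^j,\qquad \|F_a\|_1\le t/2,\qquad
\sum_a|F_a(e)|\le t/W\quad\text{for each edge }e,
\]
where the last bound holds because $R^i$ is doubly stochastic. Define
$\tilde F_a$ in the same way from the estimates. It differs from $F_a$ by at most
$t/(Wn^3)$ on each edge. Hence $\|\tilde F_a\|_1\le t$,
$\sum_a|\tilde F_a(e)|\le2t/W$, and
$\|\partial\tilde F_a-\partial F_a\|_1\le t/n$.

If $a=b$, list empty paths. For $a\ne b$ in the same cluster, let
$F=\tilde F_a-\tilde F_b$. Its divergence is within $1/2+o(1)\le2/3$ of
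$\mathbf 1_a-\mathbf 1_b$ in $\ell_1$-norm. The flow $8TF$ is integral, so its
decomposition contains at least $8T/3$ paths from $a$ to $b$. Their total length
is at most $16Tt$, so at most $4T/3$ of them have more than $12t$ edges. List $T$
of the others. The fraction of listed paths through $e$ is at most
$8(|\tilde F_a(e)|+|\tilde F_b(e)|)$. Summing over the pairs gives at most
$16t\Delta/W=\Delta\beta/W$.
\end{proof}

\subsection{Nearly Perfect Matchings}

Approximate Euler partitions are local, and so $O(s)$ of them fit into one step.

\begin{lemma}\label{lm:near}
Let $H$ be a bipartite multigraph of size $n^{O(1)}$ and maximum degree at most
$q$. From a random seed of $O(\log n)$ bits one can compute in logspace a
matching $M$ such that each edge is in $M$ with probability at most $1/q$, and
$\E|M|\ge(1-1/\alpha)|E(H)|/q$.
\end{lemma}

\begin{proof}
Let $\epsilon=\alpha^{-2}$ and $Q=\alpha^4$. Sample the edges pairwise
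independently with probability $Q/q$. At each vertex discard all sampled edges
after the first $Q$, and call the result $H_0$. The sampled degree $X$ of a
vertex has mean $m\le Q$ and variance at most $m$. If $m\ge Q/2$ then
$\E(X-Q)^+\le\sqrt m$, and otherwise $\E(X-Q)^+\le2m/Q$. Both bounds are at most
$2\epsilon m$, so $\E|E(H_0)|\ge(1-4\epsilon)|E(H)|Q/q$.

We next halve the degree bound $\log Q=4s$ times, each time with fresh random
bits. To get $H_{i+1}$ from $H_i$, pair consecutive edges of $H_i$ at each vertex
and call paired edges \emph{mates}. This arranges the edges in trails, each of
which is open, or closed and of even length. A \emph{move} goes from an edge to
a mate. Read the name of an edge $e$ as a polynomial $\varphi_e$ of degree
$O(\log n)$ over the field with $\alpha^{20}$ elements. Give $e$ the label
$\kappa_1\varphi_e(\kappa_0)+\kappa_2$, for random field elements
$\kappa_0,\kappa_1,\kappa_2$, and order the labels arbitrarily. Each label is
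uniform, and the labels of two edges are within total variation
$O(\alpha^{-20}\log n)$ of being independent.

From $e$, make up to $Q$ moves in each direction along its trail, and find the
first occurrence of the least label seen. The \emph{bit} of $e$ is the parity of
the number of moves to that occurrence. Call $e$ \emph{consistent} if all its
mates have the opposite bit. Toss one coin, and let $H_{i+1}$ consist of the
consistent edges whose bit equals the coin. No two mates survive, so the degree
bound halves. Each edge survives with probability at most $1/2$.

Fix $H_i$ and $e$, and let $U$ be the set of edges within $Q+1$ moves of $e$.
Their labels are distinct except with probability $\epsilon$. If they are
distinct and the least one is within $Q-1$ moves of $e$, then $e$ and its mates
find the same edge, and $e$ is consistent. If the least one is farther away, then
$|U|\ge Q$ and it belongs to one of at most four edges. Call a label \emph{low}
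if it is in the lowest $\epsilon$ fraction. One of these four edges has a low
label with probability at most $4\epsilon$. By Chebyshev's inequality, $Q$ given
edges have no low label with probability at most $2\epsilon$. So $e$ survives
with probability at least $(1-7\epsilon)/2$. Thus $M=H_{4s}$ has the required
properties, as $(1-4\epsilon)(1-7\epsilon)^{4s}\ge1-1/\alpha$. The seed has
$O(\log n+s^2)=O(\log n)$ bits.

To bound the space, keep a single cursor that names an edge of $H_0$, and a
single scratch area of $O(\log n)$ bits. Moving the cursor to an adjacent edge of
$H_0$ can be specified, and later undone, with $O(\log Q)$ bits. We test whether
the edge under the cursor is in $H_{i+1}$ by a procedure that calls the test for
$H_i$ and restores the cursor when it ends. A mate is found by testing the at
most $Q$ edges at an endpoint. A sequence of moves along a trail is undone by
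moving back equally often. The procedure therefore stores only $O(1)$ counters,
labels and positions in adjacency lists, which take $O(s)$ bits. The whole
recursion uses $O(\log n+s^2)=O(\log n)$ space.
\end{proof}

\subsection{Heavy Arcs and Strands}

Let $x$ be as in Proposition~\ref{prop:main}. A \emph{state} $(u,\cP,h,\cG)$
consists of the following objects.
\begin{itemize}
\item[(I1)] A flow $u\ge x$ with $\partial u=A\,\partial x$ for a positive integer
$A$. An arc $e$ is \emph{heavy} if $u_e\ge W$, and \emph{light} otherwise. A
\emph{heavy component} is a connected component of the graph on $V$ formed by the
heavy arcs, with directions ignored.
\item[(I2)] A multiset $\cP$ of at most $2qn$ paths, called \emph{strands}. No
strand traverses a light arc backward, and at most $u_e$ strands contain any arc
$e$.
\item[(I3)] An integral flow $h$, supported on heavy arcs, with $|h|\le u$ and
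$\partial(h+[\cP])=\partial x$.
\item[(I4)] A list $\cG$ of $q^4n^6$ integral flows $g$, each supported on heavy
arcs and satisfying $\partial(g+[\cP])\equiv0\pmod q$, such that $\avg|g|\le u$.
Here $\avg$ is the average over the list.
\end{itemize}
The state has \emph{size at most $\mu$} if $|\cP|\le\mu$,
$\avg\|\partial g\|_1\le\mu$, and at most $\mu/q$ heavy components contain an end
of a strand. The flow $u$ will only increase, so heavy arcs stay heavy.

The strands are the part of the solution that may still use light arcs, and we
want to eliminate them while keeping $A$ small. The next lemma replaces most
strands by a flow on arcs that it makes heavy. It makes progress until only
about $W/\alpha$ strands per heavy component remain. At that point the list $\cG$
will tell us how to join strands through most components with low congestion.

\begin{lemma}\label{lm:main}
Let $u,\cP$ satisfy (I1) and (I2), and suppose that at most $N\le n$ heavy
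components contain an end of a strand. In $O(\log\log n)$ steps one can find
$\cK\subseteq\cP$, an integral flow $f$ and a flow $w\ge0$ such that
\begin{itemize}
\item[(i)] $|\cP\setminus\cK|\le(4|\cP|+2NW)/\alpha$ and $\partial f=\partial[\cK]$;
\item[(ii)] $w_e\ge\max\{|f_e|,W\}$ whenever $f_e\ne0$;
\item[(iii)] $w\le\alpha^{O(1)}(u+W)$, and for some positive integer
$C=\alpha^{O(1)}$ the flow $w-Cu$ is a circulation with entries in $T^{-1}\Z$,
where $T=Wn^4/4$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Blocks.} Take a spanning forest of the heavy arcs, and for each tree a
closed tour that traverses each arc twice. Attach each strand end to the first
visit of its vertex. List the ends in each tree in tour order, and cut the list
into \emph{blocks} of $W$ ends, the last possibly smaller. There are
$\nu\le2|\cP|/W+N\le n^2$ blocks. The \emph{territory} of a block is the subtree
traversed between its first and last end. Each arc is in at most two
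territories. Fix a root in each territory.

Let $B$ be the multigraph whose vertices are the blocks and whose edges are the
strands. Its maximum degree is at most $W$. For a strand $\sigma$ from block $a$
to block $b$, let $\hat\sigma$ be $[\sigma]$ plus the tree path from the root of
$a$ to the start of $\sigma$, plus the tree path from the end of $\sigma$ to the
root of $b$. A flow $\phi$ on $B$ \emph{lifts} to the flow
$\hat\phi=\sum_\sigma\phi_\sigma\hat\sigma$ on $G$. The divergence of $\hat\phi$
is obtained by placing $\partial\phi(a)$ at the root of each block $a$. We call
$\hat\phi-\sum_\sigma\phi_\sigma[\sigma]$ the \emph{tree part} of $\phi$. It is
supported on heavy arcs, and its entries have absolute value at most
\begin{equation}\label{eq:tree}
2\max_a\sum_{\sigma\text{ at }a}|\phi_\sigma|,
\end{equation}
where a strand is counted once for each of its ends in $a$.

\emph{Replacing the strands.} Apply Lemma~\ref{lm:cluster} to $B$, and let $B'$ be
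the subgraph that keeps only the edges within clusters. Apply the lemma again to
$B'$, and let $\cK$ be the edges of $B'$ within the new clusters. Then
$|\cP\setminus\cK|\le2\nu W/\alpha$, which gives the bound in (i).

Let $\phi^0$ be the indicator vector of $\cK$. The numbers $\partial\phi^0(a)$ lie
in $[-W,W]$ and sum to zero on each cluster of $B'$. Order each such cluster so
that all prefix sums lie in $[-W,W]$: append a negative term when the current
sum is positive, append a positive term otherwise, and put the zeros last. This
needs only two pointers and a running sum.

We use the second claim of Lemma~\ref{lm:select} to choose, for every two
consecutive blocks in a cluster, one of the listed paths of $B'$ between them.
The resources used by a path are the blocks that it visits and the arcs of $G$ on
its strands. By Lemma~\ref{lm:cluster}(ii) with $\Delta=2$, a block has load at
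most $2\beta$, and an arc $e$ has load at most $2\beta u_e/W$. Let $m_\sigma$ be
the number of chosen paths that contain $\sigma$, and let $\Gamma=12\ell\beta^2$.
A path has at most two edges at a block and at most $\beta$ edges in all, so
\begin{equation}\label{eq:mult}
\sum_{\sigma\text{ at }a}m_\sigma\le\Gamma\quad\text{for each block }a,\qquad
W\sum_{\sigma\ni e}m_\sigma\le\Gamma(u_e+W)\quad\text{for each arc }e.
\end{equation}
Send each prefix sum along the corresponding chosen path. This gives an integral
flow $\phi$ on $B'$ with $\partial\phi=\partial\phi^0$ and
$|\phi_\sigma|\le Wm_\sigma$. Let $f$ be $\hat\phi$ minus the tree part of
$\phi^0$. Then $\partial f=\partial[\cK]$. Put $M=\{\sigma:m_\sigma>0\}$. The flow
$f$ is supported on heavy arcs and on arcs of strands in $M$, and by
\eqref{eq:tree} and \eqref{eq:mult},
\begin{equation}\label{eq:f}
|f_e|\le\Gamma(u_e+W)+2W\Gamma+2W\le5\Gamma(u_e+W).
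\end{equation}

\emph{Making the support of $f$ heavy.} The two end blocks of a strand
$\sigma\in M$ lie in one cluster of $B$. Let $\pi_\sigma$ be the average of the
listed paths of $B$ from its first block to its last, viewed as a unit flow. Then
\[
\psi=W\sum_{\sigma\in M}\mathbf 1_\sigma-W\sum_{\sigma\in M}\pi_\sigma
\]
is a circulation on $B$. By Lemma~\ref{lm:cluster}(ii) with $\Delta=\Gamma$, the
second term has absolute value at most $\Gamma\beta$ on every edge of $B$. Write
the circulation $\hat\psi$ as $W[M]+\xi$. The flow $\xi$ consists of the strands
in the second term, which contribute at most $\Gamma\beta u_e$ to an arc $e$, and
of the tree part. The latter vanishes on light arcs, and on heavy arcs it is at
most $2(W\Gamma+W\Gamma\beta)\le4\Gamma\beta u_e$ in absolute value. So
$|\xi|\le5\Gamma\beta u$.

Let $w^0=\hat\psi+8\Gamma\beta u$. On a light arc all strands run forward. Hence
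$w^0_e\ge u_e$, and $w^0_e\ge u_e+W$ if $e$ lies on a strand of $M$. On a heavy
arc \eqref{eq:mult} gives $W[M]_e\ge-2\Gamma u_e$, and so
$w^0_e\ge u_e\ge(u_e+W)/2$. Thus $w^0\ge0$ everywhere, and $w^0\ge(u+W)/2$ on the
support of $f$. By \eqref{eq:f}, $w=10\Gamma w^0$ satisfies (ii). It satisfies
(iii) with $C=80\Gamma^2\beta$, because
$|\hat\psi|\le\Gamma(u+W)+5\Gamma\beta u$.
\end{proof}

\subsection{The Algorithm}

We first define the subroutine \textsc{Phase}, which transforms a state in three
stages.

\begin{description}
\item[A. Absorb.] Apply Lemma~\ref{lm:main} $2s$ times, always with the same $u$.
After each application remove $\cK$ from $\cP$, and add $f$ to $h$ and to every
$g\in\cG$. At the end, add the $2s$ flows $w$ to $u$.

\item[B. Match.] Repeat the following $2s$ times.
\begin{enumerate}
\item Decompose each $g\in\cG$ by Lemma~\ref{lm:basic}(c) and discard the cycles.
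At each vertex, divide the path ends into groups of size $q$ and at most one
smaller group. The groups are the vertices, and the paths are the edges, of a
bipartite multigraph $H_g$.
\item For each seed in Lemma~\ref{lm:near}, take the resulting matching $M$ of
$H_g$ and form the \emph{candidate} $g'=[E(H_g)]-q[M]$.
\item Replace $\cG$ by a list of $q^4n^6$ candidates on which the averages of
$\|\partial g'\|_1$ and of every $|g'_e|$ are within one of their averages over
all candidates. Replace $u$ by $3u$.
\end{enumerate}

\item[C. Splice.] A flow $g$ \emph{closes} a heavy component $S$ if
$\partial(g+[\cP])$ vanishes at every vertex of $S$. Call $S$ \emph{closed} if at
least half of the flows in $\cG$ close it.
\begin{enumerate}
\item On each closed component, average the flows that close it, and round the
average to an integral flow by Lemma~\ref{lm:basic}(a). Decompose these flows,
discard the cycles, and let $\cP^*$ be the resulting paths.
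\item At each vertex of a closed component, pair the paths of $\cP\cup\cP^*$ that
end there with those that start there, and concatenate them. Discard the closed
walks and erase the loops of the others. The nonempty paths that remain form the
new $\cP$.
\item Replace $h$ by $h-[\cP^*]$, set every $g$ to zero on the closed components,
and replace $u$ by $4u$.
\end{enumerate}
\end{description}

The complete algorithm is as follows.

\begin{description}
\item[Input:] A flow $x$ as in Proposition~\ref{prop:main}.
\item[Output:] A nonnegative integral flow $y$ with $\partial y=\partial x/q$.
\item[1.] Let $u=x$ and $h=0$, let $\cG$ consist of zero flows, and let $\cP$
contain $x_e$ copies of each arc $e$. Set $\mu=2qn$.
\item[2.] While $\mu\ge q$, run \textsc{Phase} and replace $\mu$ by $\mu/\lambda$.
\item[3.] Add a multiple of $x$ to $u$ so as to round $A$ up to a power of two. Set
\[
\bar u=\frac{u}{Aq},\qquad \bar h=\frac hq,\qquad
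\eta=\frac1{A\lambda(4A)^3},\qquad \gamma=\frac\eta\ell .
\]
\item[4.] Round $\bar h$ to $y\in\gamma\Z^E$ by Lemma~\ref{lm:basic}(a). While
$\|\bar h-y\|_\infty>4\eta$, add $\textsc{Sample}(\bar h-y)$ to $y$.
\item[5.] Add $\textsc{Sample}(\bar u-y)$ to $y$.
\item[6.] While $\gamma<1$: partition the arcs on which $y_e/\gamma$ is odd into
closed trails, ignoring directions; send $\gamma$ units around each trail; and
double $\gamma$.
\end{description}

\subsection{Correctness and Complexity}

\begin{lemma}\label{lm:phase}
Each call of \textsc{Phase} in the algorithm turns a state of size at most $\mu$
into a state of size at most $\mu/\lambda$. It takes $O(s\log\log n)$ steps, and
multiplies $A$ and $\|u\|_\infty+W$ by at most $\alpha^{O(1)}$.
\end{lemma}

\begin{proof}
\emph{Stage A.} By Lemma~\ref{lm:main}(i), the divergences of $h+[\cP]$ and
$g+[\cP]$ do not change. By (ii), adding the flows $w$ makes the supports of all
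the flows $f$ heavy, and restores $|h|\le u$ and $\avg|g|\le u$. By (iii), $A$ is
multiplied by $1+2sC$, and $\|u\|_\infty+W$ by at most $\alpha^{O(1)}$.

We have $NW\le\mu/\lambda$, so one application reduces the number of strands from
$p$ to at most $(4p+2\mu/\lambda)/\alpha$. After $2s$ applications,
\begin{equation}\label{eq:strands}
|\cP|\le\Bigl(\frac4\alpha\Bigr)^{2s}\mu+\frac{4\mu}{\lambda\alpha}
\le\frac{5\mu}{\lambda\alpha}.
\end{equation}
Each removed strand adds at most $2$ to $\|\partial g\|_1$, so now
$\avg\|\partial g\|_1\le3\mu$.

\emph{Stage B.} A candidate $g'$ formed from $g$ is supported on heavy arcs, and
$\partial g'\equiv\partial g\pmod q$. Each path is in $M$ with probability at most
$1/q$, so $\E|g'|\le2|g|$.

A group of size $d$ contributes at most $q-d$ to $\|\partial g'\|_1$ if it is
matched, and at most $d$ otherwise. It is matched with probability $d'/q$ for
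some real $d'\le d$. Its expected contribution is therefore at most
\[
\frac{d'}q(q-d)+\Bigl(1-\frac{d'}q\Bigr)d
=\frac{2d(q-d)}q+(d-d')\frac{2d-q}q\le2\min\{d,q-d\}+(d-d').
\]
The minimum is zero for full groups. For the smaller group at a vertex $v$ it is
at most $|\partial[\cP](v)|$, since
$\partial g(v)\equiv-\partial[\cP](v)\pmod q$. The terms $d-d'$ sum to
$2(|E(H_g)|-q\,\E|M|)\le\|\partial g\|_1/\alpha$. Hence
\begin{equation}\label{eq:match}
\E\|\partial g'\|_1\le4|\cP|+\|\partial g\|_1/\alpha .
\end{equation}

We also need a bound for every individual flow. The quantity $\|\partial g\|_1$
starts at zero. It grows by at most $4qn$ in Stage A and by at most $qn$ in an
iteration of Stage B, and it does not grow in Stage C. The algorithm has $O(s)$
phases, so $\|\partial g\|_1\le qn^2$ throughout. Every candidate then has entries
of absolute value at most $q^2n^2$. By Chebyshev's inequality, $q^4n^6$ pairwise
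independent uniform candidates estimate any one of the at most $n+1$ averages to
within one, except with probability $n^{-2}$. So the new list exists, and it can
be found by enumerating seeds. Since $u\ge1$, we get $\avg|g'|\le2u+1\le3u$, and
(I4) is restored.

By \eqref{eq:strands}, \eqref{eq:match} and $\mu\ge q$, after $2s$ iterations
\begin{equation}\label{eq:defect}
\avg\|\partial g\|_1\le\frac{3\mu}{\lambda^2}+2(4|\cP|+1)
\le\frac{45\mu}{\lambda\alpha}.
\end{equation}
This stage multiplies $u$ by $3^{2s}=\alpha^{O(1)}$.

\emph{Stage C.} If $g$ does not close $S$, then by (I4) the component $S$
contributes at least $q$ to $\|\partial(g+[\cP])\|_1$. By \eqref{eq:strands} and
\eqref{eq:defect}, the average of this norm is at most $55\mu/(\lambda\alpha)$.
So at most $110\mu/(\lambda\alpha q)\le\mu/(\lambda q)$ components are not closed.

On a closed component, the average of the closing flows has divergence
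$-\partial[\cP]$ and absolute value at most $2u$. After rounding, the bound is
$2u+n\le3u$, since the arcs are heavy. Thus $\cP^*$ uses only heavy arcs, at most
$4u_e$ paths of $\cP\cup\cP^*$ contain $e$, and equally many of these paths start
and end at each vertex of a closed component. So the pairing exists.

The new strands satisfy (I2) for $4u$, and their sum has divergence
$\partial([\cP]+[\cP^*])$. This gives (I3). On closed components both the new
strands and the new flows $g$ have zero divergence, and elsewhere these
divergences are unchanged. This gives (I4). Each new strand comes from a walk
that begins with a distinct old strand, and has both ends in components that are
not closed. Neither $|\cP|$ nor $\|\partial g\|_1$ has grown, and increasing $u$
can only merge heavy components. So the new state has size at most $\mu/\lambda$.

The three stages take $O(s\log\log n)$, $O(s)$ and $O(1)$ steps.
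\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Line 1 creates a state of size at most $2qn$. Since $\lambda^s\ge n$, line 2 runs
$O(s)$ phases. By Lemma~\ref{lm:phase} it ends with a state of size less than $q$.
No heavy component then contains an end of a strand, so $\cP$ is empty and
$\partial h=\partial x$. Moreover $A=\alpha^{O(s)}=2^{O(s^2)}$.

After line 3, the flows $\bar u\ge0$ and $\bar h$ both have divergence
$\partial x/q$. The flow $\bar h$ is supported on heavy arcs, $|\bar h|\le A\bar u$,
and
\begin{equation}\label{eq:slack}
\bar u_e\ge\frac1{A\lambda}=(4A)^3\eta\qquad\text{on every heavy arc.}
\end{equation}
From now on we only add circulations to $y$, so $\partial y=\partial x/q$
throughout. In line 4, $y$ stays on heavy arcs. The quantity
$K=\|\bar h-y\|_\infty/\eta$ starts at $n$ or less. By Lemma~\ref{lm:cycles}, an
iteration reduces it to at most $(K+1)^{3/4}$, which is at most $K^{0.9}$ when
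$K\ge4$. So line 4 has $O(\log\log n)$ iterations.

We claim that $y\ge0$ after line 5. Let $z=\bar u-y$ before that line. On a light
arc $y_e=0$ and $z_e>0$, so the new value is nonnegative by the sign condition in
Lemma~\ref{lm:cycles}. On a heavy arc $|z_e|\le(A+1)\bar u_e+4\eta$, and so
$|z_e|/\eta+1\le4A\bar u_e/\eta$ by \eqref{eq:slack}. The new value of $y_e$
therefore differs from $\bar u_e$ by at most
\[
\eta\,(4A\bar u_e/\eta)^{3/4}=\bar u_e\bigl((4A)^3\eta/\bar u_e\bigr)^{1/4}
\le\bar u_e .
\]
This proves the claim.

Line 6 is the procedure of~\cite{cohen}. Since $\partial y$ is integral, the arcs
with $y_e/\gamma$ odd have even degree at every vertex. Each of them carries at
least $\gamma$ and changes by $\pm\gamma$. So $y$ stays nonnegative and becomes a
multiple of $2\gamma$. It is integral after $\log(1/\gamma)=O(s^2)$ iterations.

In total there are $O(s^2\log\log n)$ steps. The entries of $u$ are always
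multiples of $1/T$ and are at most $2^{O(s^2)}q\le nq$. We bounded the number of
strands and the flows in $\cG$ above. So every intermediate object has size at
most $n^c$ for an absolute constant $c$.

For the space bound, compose the steps by recomputing each bit of the input of a
step whenever it is needed. By Theorem~\ref{thm:walk} every step uses
$\tO(\log n)$ space, and the total is $\tO(s^2\log n)=\tO(\log^{5/3}n)$.

For the parallel bound, a logspace function can be computed in $O(\log n)$ time
on an EREW PRAM with polynomially many processors~\cite{kr}. We estimate the walk
probabilities by simulating polynomially many independent walks. This is a
logspace function of the input and a string of random bits. By Hoeffding's
inequality, all estimates have the required accuracy except with probability
$2^{-n}$. Running the steps one after another takes time
$O(\log^{5/3}n\log\log n)$.
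\end{proof}

\begin{remark}
Estimating walk probabilities is the only step that we do not perform in
logspace, and the only use of randomness in the parallel algorithm. A
deterministic logspace estimator would make both algorithms deterministic, with
the bound $O(\log^{5/3}n\log\log n)$. A recent preprint~\cite{bpl} announces
$\mathrm{L}=\mathrm{BPL}$. We do not rely on it.
\end{remark}

\section{Matchings and General Flows}\label{sec:general}

We now remove the upper bounds on the arcs and the large denominators, using
only logspace computations.

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Round loops arbitrarily, subtract $\lfloor x_e\rfloor$ from the other arcs, and
delete the arcs that become zero. Replace each remaining arc $e=(a,b)$ by a new
vertex $v_e$, an arc $(a,v_e)$ of value $x_e$, and an arc $(b,v_e)$ of value
$1-x_e$. The divergence remains integral. In a nonnegative integral flow with the
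same divergence, the two arcs into $v_e$ carry $y_e$ and $1-y_e$ for some
$y_e\in\{0,1\}$, and these values give the required rounding. It thus suffices,
given $x\in(0,1)^E$ with integral divergence, to find a nonnegative integral flow
with divergence $\partial x$. We enlarge $n$ polynomially to fit the new instance.

Let $x^0=\lfloor qx\rfloor$, so that $\|q\,\partial x-\partial x^0\|_1\le2n$. Call
an arc \emph{big} if $x_e\ge1/(2n)$, and consider the components of the graph on
$V$ formed by the big arcs. The net flow of $x$ out of such a component is an
integer of absolute value at most $1/2$, so it is zero.

Contract these components and ignore loops. In the contracted graph, the
divergence of $x^0$ has $\ell_1$-norm at most $2n$, so Lemma~\ref{lm:basic}(c)
yields at most $n$ paths. Subtract them from $x^0$ to obtain a flow $x^1\ge0$ on
$G$. Big arcs are unchanged, and every other arc changes by at most $n$. Now
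$q\,\partial x-\partial x^1$ sums to zero on each component and has $\ell_1$-norm
at most $2n+2n^2$. Route it along a spanning forest of the big arcs. Each big arc
had value at least $q/(2n)$ and changes by at most $n+n^2$.

The result is an integral flow with entries in $[0,2q]$ and divergence
$q\,\partial x$. Delete its zero arcs and apply Proposition~\ref{prop:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
Direct the edges from left to right, and apply Theorem~\ref{thm:flow} to the flow
with value $1/d$ on every edge. The rounded flow has values in $\{0,1\}$ and
exactly one unit at each vertex.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
For (b), create a vertex for each row and each column, and one more vertex $r$.
Send each row sum from $r$ to its row, each entry from its row to its column, and
each column sum from its column to $r$. This is a circulation, and
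Theorem~\ref{thm:flow} rounds it. Part (a) is the special case of a doubly
stochastic matrix, whose zero entries stay zero. For (c), partition the edges
into closed trails and orient each trail. Split every vertex into a copy for its
outgoing arcs and a copy for its incoming arcs. The result is a regular bipartite
graph, and a perfect matching in it is a $2$-factor of the original graph.
\end{proof}

\begin{remark}
Unlike Cohen's algorithm, ours does not control a linear cost function, and it
uses a large polynomial number of processors. We leave open whether flow rounding
is in logspace, and whether a full decomposition of a regular bipartite graph
into perfect matchings can be found in $o(\log^2n)$ space for all degrees.
\end{remark}

\end{document}
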